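# Existence of pseudoconcave CR structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a compact almost CR manifold of type $(n,1)$, with $n\ge 21$. We show that its structure is homotopic to a real analytic pseudoconcave CR structure. If $M$ is stably parallelizable, for instance a homotopy sphere or a torus, then it has a pseudoconcave immersion in $(\mathbb{CP}^1)^{n+1}$, for which the field $\mathcal K(M)$ of CR meromorphic functions has the largest possible transcendence degree $n+1$. We also show that a compact connected almost complex manifold with nonempty boundary, of complex dimension at least $22$, has a complex structure with pseudoconcave boundary.

**Contents**

Introduction

1. Preliminaries
2. Real hypersurfaces in $\mathbb{CP}^1\times\mathbb R^4$
3. The local problem
4. Pseudoconcave CR structures on compact manifolds
5. Fields of meromorphic functions

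## Introduction

By a theorem of Siegel [Si], the transcendence degree of the field of meromorphic functions on a compact complex manifold is bounded by the dimension. Andreotti [A] found that pseudoconcavity can take the place of compactness. Hill and Nacinovich [HN3] then proved the theorems of Siegel and Chow for compact pseudoconcave CR manifolds. These manifolds are therefore close relatives of compact complex manifolds, and they raise the same basic question: which smooth manifolds carry such a structure?

The familiar examples are quite special. They include homogeneous manifolds (see [HN1], [HN2]), tubes around projective submanifolds [NS], and circle bundles over pseudo-Kähler manifolds [T]. The maximum principle excludes any compact example in $\mathbb C^N$, and so it also excludes producing examples in general by small perturbations. For strictly pseudoconvex structures there are topological obstructions [Bu], [P], which rule out tori of dimension at least five. Takeuchi [T] recently showed that these particular obstructions do not persist for indefinite Levi forms.

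In this paper we answer the question for CR manifolds of type $(n,1)$ with $n\ge21$: *every compact almost CR manifold has a pseudoconcave CR structure in its homotopy class* (Theorem 4.2). We prove that the structure of any compact real hypersurface can be deformed into a pseudoconcave one (Theorem 4.1). The passage from almost CR manifolds to hypersurfaces uses the recent existence theorem for complex structures on open manifolds [GLA]. On a stably parallelizable manifold we obtain, without that theorem, a structure for which the bound of [HN3] on the transcendence degree is attained (Theorem 5.1). The method also gives an existence theorem for the pseudoconcave complex manifolds of Andreotti (Theorem 5.2). The closest earlier result of this kind is that of Kasuya and Zuddas [KZ], who construct complex surfaces with strongly pseudoconcave boundary by attaching holomorphic handles.

As in the construction of contact structures in [BEM], we first use holonomic approximation [EM], [Al] to confine the problem to disjoint cells. In each cell we insert a rapidly oscillating periodic hypersurface, whose phases are indefinite Hermitian forms. This makes the Levi form indefinite, except along the crests and troughs of the oscillation. To remove these we let one of the ambient coordinates acquire poles. The topological idea is that definite folds can be eliminated from a map to the $2$-sphere, although not from a map to the plane. It is due to Saeki [Sa]; see also Gay and Kirby [GK]. We need a version for immersed hypersurfaces, which we prove in §2.

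The number $21$ comes from the method, although some lower bound on $n$ is necessary. We do not treat higher CR codimension, or $q$-pseudoconcavity for $q>1$.

## §1. Preliminaries

An almost CR manifold of type $(n,1)$ is a smooth manifold $M$ of dimension $2n+1$, with a subbundle $HM\subset TM$ of rank $2n$ and a complex structure on its fibers. Our CR manifolds are connected and have no boundary. An immersion of $M$ in a complex manifold of dimension $n+1$ induces a CR structure.

For a real function $\rho$ on a complex manifold, put $\mathcal L\rho(e)=\sum\rho_{j\bar k}e_j\bar e_k$. If $\rho$ is a local defining function of $M$, the Levi form is the restriction of $\mathcal L\rho$ to $\ker\partial\rho$. Invariantly, it is a Hermitian form on $HM$ with values in the normal bundle. We call $M$ *pseudoconcave* if the Levi form takes both signs at every point. For compact $M$ this is an open condition in the $\mathcal C^2$ topology.

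For real functions $\Phi_j$ we have the chain rule
$$\mathcal L(R\circ\Phi)(e)=\sum R_{jk}\,\partial\Phi_j(e)\overline{\partial\Phi_k(e)}+\sum R_j\,\mathcal L\Phi_j(e).\tag{1.1}$$

Besides standard handle theory [M], we use three known results.

**Theorem 1.1** ([GLA]). *An almost complex structure on a manifold without compact components is homotopic to an integrable one.*

The second is a special case of the holonomic approximation lemma, in its refined form for sections whose lower order jet is already holonomic.

**Theorem 1.2** ([Al]). *Let $\nu$ be a real line bundle over a compact manifold $M$, and let $Q\subset M$ be a polyhedron of positive codimension. Let $\sigma$ be a section of the bundle of $2$-jets of $\nu$, whose $1$-jet part is zero. For every $\epsilon>0$ there are a diffeomorphism $\psi$ of $M$, uniformly within $\epsilon$ of the identity, and a global section $f$ of $\nu$ with $\|f\|_{\mathcal C^1}<\epsilon$, whose $2$-jet is within $\epsilon$ of $\sigma$ near $\psi(Q)$.*

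**Theorem 1.3** ([HN3], Theorems 2.1, 3.1, 4.1). *Let $M$ be a compact pseudoconcave real hypersurface in a complex manifold of dimension $n+1$. Then the field $\mathcal K(M)$ has transcendence degree $d\le n+1$, and is a finite extension of $\mathbb C(f_1,\dots,f_d)$ for any transcendence basis. Elements with generically independent differentials are algebraically independent.*

Finally we fix six anticommuting Hermitian involutions $\Gamma_0,\dots,\Gamma_5$ of $\mathbb C^{16}$, for example suitable tensor products of Pauli matrices. Set
$$q_j(\zeta)=\zeta^*\Gamma_j\zeta,\qquad \zeta\in\mathbb C^{16}.$$

**Lemma 1.4.** *Let $a\in\mathbb R^6$. Every complex subspace of $\mathbb C^{16}$ of codimension at most $7$ contains unit vectors $e_\pm$ with $\sum a_jq_j(e_\pm)=\pm|a|$.*

*Proof.* The matrix $\sum a_j\Gamma_j$ has trace zero and square $|a|^2I$. For $a\ne0$ its two eigenspaces therefore have dimension $8$. ∎

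## §2. Real hypersurfaces in $\mathbb{CP}^1\times\mathbb R^4$

This section is purely topological. Let $(W,X)$ denote the coordinates of $\mathbb{CP}^1\times\mathbb R^4$. By a *domain* we mean a $6$-manifold with boundary $Y$, together with an immersion in this space. We regard it as extended slightly beyond its boundary. Points where $W=\infty$ are called *poles*.

Write $Y$ locally as $\{R\le0\}$, with $dR\neq0$. A boundary point is *vertical* if $R_X=0$. There the signature of the Hessian $R_{XX}$ does not depend on $R$, or on the coordinates used in the fibers of $W$. A vertical point is *indefinite* if $R_{XX}$ takes both signs. A *rim* is a component of the set of vertical points, without poles, on which $R_{XX}$ is positive definite.

By the Morse lemma with parameters, a rim is a curve, and it has a neighborhood with coordinates $(\sigma,v,\xi)$, $\xi\in\mathbb R^4$, in which
$$Y=\{v+|\xi|^2\le0\}.\tag{2.1}$$
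Here $\sigma$ runs along the rim, and $W$ is a local diffeomorphism depending only on $(\sigma,v)$. We say that the rim *faces* the side of its image in the $W$-plane on which $v$ increases.

**Lemma 2.1.** *Let $\gamma\subset\partial Y$ be an embedded circle without vertical points or poles, such that $W|_\gamma$ is an immersion. There is an isotopy of $\partial Y$, supported near $\gamma$, whose only new vertical points form a circle of indefinite points and a rim parallel to $\gamma$. The rim can be made to face either side.*

*Proof.* Write $x=(x_1,x')\in\mathbb R\times\mathbb R^3$ and fix $x_*>0$. Take a bump function $b\ge0$, supported near $x_*$, such that $-x_1^2+b(x_1)$ has exactly three critical points, all nondegenerate. Let $\chi$ be a nonincreasing cutoff function equal to $1$ near $0$. The critical points of
$$g_b(x)=-|x|^2+b(x_1)\chi(|x'|)\tag{2.2}$$
lie on the $x_1$-axis. They are two nondegenerate maxima and one nondegenerate point of index $3$. The added term can have arbitrarily small size and support.

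Take coordinates $(\sigma,v)$ on an immersed annulus around $W(\gamma)$, with $v$ increasing toward the chosen side and equal to $-x_*^2$ on the curve. Since $R_X\ne0$, and an oriented bundle over a circle is trivial, there are fiber coordinates $x$ near $\gamma$ in which $\gamma$ lies at $x=(x_*,0)$ and $Y=\{v\le-|x|^2\}$. Deform $-|x|^2$ linearly to $g_b$. The new maximum gives the rim, and the point of index $3$ gives the indefinite circle. ∎

We call this modification a *fin* along $\gamma$.

**Lemma 2.2.** *Let $a_1,\dots,a_l$ be compact rims of $Y$, and let $P$ be a sphere with $l$ holes. A $4$-disc bundle over $P$ can be attached to $Y$ along these circles, and the immersion extended, so that the rims disappear and all new vertical points are indefinite. The new vertical points form finitely many circles. Near each new pole the domain has the form $\{|X-X_0|\le r\}$, with $X_0$ and $r$ constant.*

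*Proof.* Realize $P$ as a plane region bounded by circles. In the coordinates (2.1) near $a_j$, consider the curve $\{\xi=0,\ v=v_0\}$, with $v_0>0$ small. Parametrize its image in the $W$-plane by the $j$-th boundary circle of $P$, oriented so that $v$ increases to the left.

By Fourier approximation and Runge's theorem, this map on $\partial P$ can be approximated in $\mathcal C^2$ by a rational function. We may assume that its poles and critical points are simple. Its boundary curves lift to graphs over $\sigma$ in the annuli $\{\xi=0\}$. We glue $P$ to the annuli along these graphs, and obtain a surface on which $W$ is a local diffeomorphism except at simple branch points.

Extend $X$ smoothly from the annuli over $P$. Make it constant near each pole. Near each branch point take a coordinate $p$ with $W=W_0+p^2$, and let $X=X_0+(\operatorname{Re}p,\operatorname{Im}p,0,0)$. Then $(W,X)$ immerses the surface.

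On a tubular neighborhood of the surface choose a function $F\ge0$ which vanishes exactly on the surface, and has positive definite normal Hessian. Using a partition of unity we may arrange that $F=|\xi|^2$ near the rims, that $F=|X-X_0|^2$ near the poles, and that near each branch point, in centered coordinates,
$$F=|W-(X_1+iX_2)^2|^2+X_3^2+X_4^2.$$

Consider $\{F\le r^2\}$ for small $r$. Away from the branch points the surface is transverse to the fibers of $W$, so the boundary has no vertical points there. Near a branch point the vertical points are $X=0$, $|W|=r$. At these points the quadratic part of $F$ in $X$ is
$$-2\operatorname{Re}\big(\overline W(X_1+iX_2)^2\big)+X_3^2+X_4^2,$$
which is indefinite.

Finally, join this tube to (2.1) by $\{|\xi|^2\le\mu(v)\}$, where $\mu>0$, $\mu(v)=-v$ for $v\le-2r^2$, and $\mu(v)=r^2$ for $v\ge0$. The joint has no vertical points. ∎

The group $\Lambda=\mathbb Z\times\mathbb Z^4$ acts by translations in $(\operatorname{Re}W,X)$.

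**Proposition 2.3.** *There is a $\Lambda$-equivariant isotopy of $\mathbb C\times\mathbb R^4$, supported where $\operatorname{Im}W$ is bounded, which carries $\{\operatorname{Im}W=0\}$ to a hypersurface $S$ with the following property. Every vertical point of $S$ is either indefinite, or lies on a compact rim of one of the two sides of $S$. There are finitely many rims modulo $\Lambda$.*

*Proof.* Start with the graph $\operatorname{Im}W=g(X)$, where $g=\sum\cos2\pi X_j$. Its vertical points are indefinite, except along the lines over the maxima and minima of $g$. These lines are noncompact rims, and we must turn them into circles. We treat the maximum, working in the region $g>3$. The minimum is treated symmetrically in the region $g<-3$.

Take Morse coordinates $x$ on a small ball $B$ around the maximum, so that $g=4-|x|^2$. Choose a curve $\gamma$ in the graph, without vertical points and embedded modulo $\Lambda$, such that $W\circ\gamma$ is an immersion and
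$$\gamma(\sigma+1)=\gamma(\sigma)-(1,0).$$
We also require that, over a short interval $J$ of values of $\operatorname{Re}W$, the part of $\gamma$ with $X\in B$ is a single segment. On this segment $x=(x_*,0)$, with $x_*$ small, and $\operatorname{Re}W$ is *increasing*. For example, let $W\circ\gamma$ drift to the left, making one loop with a flat top in each period. Lift it to the graph, separating its double points in the level $3$-spheres of $g$.

Add a periodic fin along $\gamma$, facing the left of the direction of travel. Along the segment use the coordinates $x$. Over $J\times B$ the hypersurface is now the graph of $4+g_b$, with $g_b$ as in (2.2).

There is a loop of Morse functions, based at $g_b$ and fixed near $\partial B$, which exchanges the two maxima. To obtain it, first deform $b$ to an even function, keeping $b\ge0$ and keeping exactly three nondegenerate critical points. This can be done by adding a large multiple of an even cutoff function, nonincreasing in $|x_1|$ and constant on an interval containing $\operatorname{supp}b$, and then deforming on that interval. Next rotate the $(x_1,x_2)$-plane through the angle $\pi$. Then reverse the first deformation.

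Insert this loop over $J$, with $\operatorname{Re}W$ as its parameter, and do the same over the translates of $J\times B$. This is an isotopy of graphs. The critical point of index $3$ gives only indefinite vertical points.

Now follow a rim. It runs along the original line from $J$ to $J+1$, where it passes to the fin. It follows the fin in the direction of $\gamma$, and so returns to the left end of $J$. Over $J$ it passes back to the original line. Thus every rim closes up. ∎

The next proposition removes a compact rim without changing the topology.

**Proposition 2.4.** *Let $a$ be a compact rim of $Y$. Let $O\cong S^1\times D^4$ be a neighborhood of $a$ in $\partial Y$, containing no poles and no other vertical points. There are an extension of the immersion to $Z=O\times[0,1]$, attached outside $Y$ along $O\times\{0\}$, and smooth functions $T:Z\to[0,1]$ and $\beta:O\to[0,1]$, such that:*

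*(i) $\beta=0$ near $\partial O$. The function $T$ equals the second coordinate near $\partial Z$ and near the closure of $\{\beta<1\}$, and $0<T<1$ on $O\times(0,1)$.*

*(ii) All vertical points of the hypersurface $\{T=\beta\}$ are indefinite.*

*(iii) The critical set of $T$ consists of finitely many nondegenerate points of index $3$, and of finitely many points and circles near which*
$$T=c+|X-X_0|^2-G(W),\qquad 0<c<1.\tag{2.3}$$
*Here $G$ is one of the functions $|W-W_0|^2$, $(|W-W_0|-r_0)^2$ with $r_0>0$, or $|W|^{-2}$, and the critical set is $\{X=X_0,\ G=0\}$.*

*(iv) For $R_0$ large, (2.3) holds with $G=|W|^{-2}$ on each entire component of $\{|W|\ge R_0\}$.*

*Proof.* Add the solid torus $\{(|W|-2)^2+|X|^2\le1\}$ to $Y$ as a separate component. Its vertical points form two rims $a_1,a_2$, which face opposite sides. Add a fin along the circle $\{|W|=2,\ X=(1,0,0,0)\}$, producing a third rim $a_3$. Apply Lemma 2.2 to $a,a_1,a_2,a_3$.

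The solid torus consists of a $0$-handle and a $1$-handle. Let $\alpha$ be its core. The sphere with four holes contributes three $1$-handles, along arcs from $a_1$ to the other holes, and one $2$-handle. The arc to $a$ cancels the $0$-handle. The other two arcs give generators $s_1,s_2$. After the $1$-handles are attached, the part of the boundary which replaces $O$ has free fundamental group on $a,\alpha,s_1,s_2$.

Modulo $s_1$ and $s_2$, the attaching circle of the $2$-handle represents a conjugate of
$$a^{\pm1}\alpha^{e_1+e_2+e_3},$$
where $e_j=\pm1$ records the boundary orientation of $a_j$. Since $a_1$ and $a_2$ face opposite sides, $e_1+e_2=0$. So this class is $a^{\pm1}\alpha^{\pm1}$.

Choose disjoint embedded loops representing $s_1$ and $s_2$. By general position they miss the attaching circle of the $2$-handle, and hence may be taken in the new boundary. We may also assume that they miss the vertical points and poles, and that $W$ immerses them. Add fins along them, and apply Lemma 2.2, with $l=1$, to each new rim. No rim remains in the modified part of the boundary, and all its vertical points are indefinite.

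In a $5$-manifold, homotopic embedded circles are isotopic. Hence the last two $2$-handles cancel $s_1$ and $s_2$. The attaching circle of the first $2$-handle is then isotopic to one which crosses the belt sphere of $\alpha$ exactly once, so these handles cancel too.

Push the new boundary slightly outward, so that it is disjoint from $O$, keeping its form near the poles. The region $Z$ between it and $O$ is a product cobordism, relative to a thin collar over a neighborhood of $\partial O$. If the push is small, the top of $Z$ still has only indefinite vertical points. For the same reason, the graph of a fixed cutoff function $\beta$ in this collar has no vertical points.

Near each pole of the attached surfaces, reshape the tube as
$$|X-X_0|^2\le |W|^{-2}+\kappa,$$
with $\kappa>0$ small. This can be done by changing only its radius, which creates no vertical points. The part with $|W|\ge R_0$ is a standard $2$-handle. Its complement in $Z$ is built from handles of index $1$ and $2$. Attach the polar handles last, and choose a corresponding Morse function $T$, given on them by (2.3) with $c=1-\kappa$. With a suitable product structure on $Z$, it satisfies (i), (ii) and (iv).

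To obtain (iii) we change $T$ in small balls around its other critical points. At a point of index $2$, the Morse lemma and a diffeomorphism supported in the ball give (2.3), with $G=|W-W_0|^2$.

At a point of index $1$, write $T=c-\xi_1^2+\xi_2^2+\dots+\xi_6^2$. Add a small radial bump in $(\xi_2,\xi_3)$, cut off in the other variables, which replaces the minimum in that plane by a nondegenerate maximum and a nondegenerate circle of minima. We get a critical point of index $3$ and a critical circle. The circle has a neighborhood $S^1\times\mathbb R\times\mathbb R^4$ on which $T=c'-s^2+|x|^2$.

An ambient isotopy of the ball takes this circle to a round circle in a $W$-plane. It can be chosen to take a small tubular neighborhood to the standard one, up to a change of framing by an element of $\pi_1(SO(5))$. That change is absorbed by a loop of rotations of $x$, which preserves $T$. This gives (2.3), with $G=(|W-W_0|-r_0)^2$. ∎

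## §3. The local problem

Let $n\ge20$. On $\mathbb C\times\mathbb C^n$ we use coordinates $w=u+iv$ and
$$y=(z,\zeta,z')\in\mathbb C^4\times\mathbb C^{16}\times\mathbb C^{n-20}.$$
Vectors in $\mathbb C^{16}$ are regarded as tangent vectors in the $\zeta$ directions.

**Theorem 3.1.** *There is a constant $\epsilon_0>0$ with the following property. Let $U\subset\mathbb R\times\mathbb C^n$ be open, let $A\subset U$ be compact, and let $h(u,y)$ be a smooth real function on $U$ with $|dh|\le\epsilon_0$. Assume that on $U\setminus A$*
$$|\mathcal Lh(e)-q_0(e)|\le\tfrac12|e|^2\quad\text{for all } e\in\mathbb C^{16}\text{ with }\partial h(e)=0.\tag{3.1}$$
*Then the graph $\{v=h(u,y)\}$ is regularly homotopic in $\mathbb{CP}^1\times\mathbb C^n$, through immersions fixed outside a compact set, to a pseudoconcave immersed hypersurface.*

Nothing is assumed about the Levi form over $A$. Outside $A$ the graph is already pseudoconcave, by (3.1) and Lemma 1.4.

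*Proof.* We first fix a model, which determines $\epsilon_0$. Given $h$, we shall then choose a large number $K$, a small number $\delta$, and a convex function $\varphi$, in this order.

**Step 1. The model.** Transport $\operatorname{Im}W$ by the isotopy of Proposition 2.3. This gives a $\Lambda$-invariant function $R(W,X,s)$, $0\le s\le1$, which equals $\operatorname{Im}W$ for $s=0$ and defines $S$ for $s=1$. Its gradient $\nabla R$ in $(W,X)$ is bounded above and away from zero.

Choose disjoint neighborhoods $O$ of the rims of $S$, and apply Proposition 2.4 to each, for the appropriate side of $S$. Do this equivariantly, so that each $Z$ is a translate, by some $(m,l)\in\Lambda$, of one of finitely many representatives. When working on this translate we write $W,X$ for $W-m,X-l$.

We flatten $T$ near its critical sets of type (2.3). Fix a small $\epsilon>0$. A *profile* is a smooth convex function $\varphi$ on $[0,\infty)$ such that
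$$\varphi'>0,\qquad \varphi'<\tfrac12\ \text{ on }[0,\epsilon],\qquad \varphi(G)=G\ \text{ for }G\ge2\epsilon.$$
Thus $\varphi'\le1$ and $0\le\varphi(G)-G\le2\epsilon$. Near each such critical set put
$$T_\varphi=T-\chi(X)\big(\varphi(G)-G\big),$$
and put $T_\varphi=T$ elsewhere. At a finite critical set, $\chi$ is a fixed cutoff function with small support, equal to $1$ for $|X-X_0|\le r$. At a pole we take $\chi\equiv1$, and extend $Z$ slightly beyond its top by the formula (2.3). We take $\epsilon$ so small that $2\epsilon<c$, and that the finite modifications stay away from the levels $0$ and $1$.

The *flat zones* are the parts of these neighborhoods where $\varphi'(G)<\frac12$ and, in the finite case, $|X-X_0|<r$. Fix also small neighborhoods of the critical points of index $3$, on whose closures the real Hessian of $T$ has signature $(3,3)$.

Outside these neighborhoods and the flat zones, $W$ is bounded on $Z$, and the functions $R=T_\varphi-s\beta$ satisfy
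$$\eta\le|\nabla R|\le C.\tag{3.2}$$
All these bounds are independent of $s\in[0,1]$ and of the profile. Indeed, where $T$ was not modified this follows from Proposition 2.4. In a modified region with $|X-X_0|\ge r$, we have $|R_X|\ge2r-O(\epsilon)$. At the remaining points $\varphi'\ge\frac12$, so $G\ge\epsilon$ and $|R_W|\ge\frac12|G_W|$. We choose $\eta$ and $C$ so that (3.2) also holds for the function $R(W,X,s)$ above.

Let $S'$ be obtained from $S$ by replacing each $O$ by $\{T_\varphi=\beta\}$. It depends on $\varphi$ only near the poles, where $|R_X|\ge2\sqrt{1-c}$. All its vertical points are indefinite.

At a vertical point, the tube $\{R(w,\operatorname{Re}z)=0\}\subset\mathbb C^5$ has Levi form $\frac14R_{XX}$. Hence, by compactness modulo $\Lambda$, there is an $\eta'>0$, independent of $\varphi$, such that
$$\text{this tube is pseudoconcave at all points of } S' \text{ where } |R_X|\le\eta'.\tag{3.3}$$

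**Step 2. Inserting $S$.** Introduce the functions
$$W=\frac{w-q_1(\zeta)-ih(u,y)}{\delta},\qquad X_j=\frac{\operatorname{Re}z_j-Kq_{j+1}(\zeta)}{\delta}\quad(1\le j\le4).\tag{3.4}$$
Choose $\tau\in\mathcal C_0^\infty(U)$, with $0\le\tau\le1$, equal to $1$ on an open neighborhood $U_1$ of $A$. Replace the graph by
$$R\big(W,X,\tau(u,y)\big)=0.\tag{3.5}$$
For small $\delta$ the derivative in $(u,v,\operatorname{Re}z)$ does not vanish, by (3.2). The same holds with $s\tau$ in place of $\tau$, for $0\le s\le1$. Hence (3.5) is obtained from the graph by a compactly supported isotopy, which stays within distance $O(\delta)$ of it.

Put
$$p=\big(u-q_1(\zeta),\ (\operatorname{Re}z_j-Kq_{j+1}(\zeta))_j\big)\in\mathbb R^5,\qquad \theta=(\operatorname{Im}z,\zeta,z').$$
These are global coordinates on $\mathbb R\times\mathbb C^n$, independent of $\delta$. Over $U_1$, in the coordinates $(W,X,\theta)$, our hypersurface is the product of $S$ with the $\theta$-space $\Theta$.

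**Step 3. Removing the rims.** Denote by $A_p$ and $(U_1)_p$ the slices of these sets in $\Theta$. For each $p$, Sard's theorem gives a function $t\in\mathcal C_0^\infty(\Theta)$, with $0\le t\le1$, such that
$$t=1\text{ near }A_p,\qquad \operatorname{supp}t\subset(U_1)_p,\qquad dt\ne0\text{ where }0<t<1.\tag{3.6}$$
The same function serves for nearby $p$, and $t=0$ serves when $A_p$ is empty. So finitely many functions suffice. For small $\delta$ we can assign to each $Z$ a function $t$ from this finite list, so that (3.6) holds for all $p$ within distance $C'\delta$ of $\delta(m,l)$. Here $C'$ is a large constant of the model. In particular, the derivatives of the functions $t$ are bounded independently of $\delta$.

Fix one $Z$, and let $\theta$ be near $\operatorname{supp}t$. We need to extend the coordinate $W$ to all $w\in\mathbb{CP}^1$. Put
$$u^*=\delta m+q_1(\zeta),\qquad \widehat W=\frac{w-u^*-ih(u^*,y)}{\delta}.$$
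Then $W-\widehat W=-i\delta^{-1}\big(h(u,y)-h(u^*,y)\big)$. Replace $W$ by
$$\widehat W+\chi_1(\widehat W)(W-\widehat W),$$
where $\chi_1$ is a fixed cutoff function equal to $1$ on a large disc. We take the disc so large that $W$ is unchanged on the part of $Z$ outside the polar flat zones.

The following estimate holds for both the original and the modified $W$, by direct differentiation and $|dh|\le\epsilon_0$.

$(*)$ *Fix $\zeta$ and $z'$, and use $(\hat w,\hat z)=(w,z)/\delta$ as coordinates on $\mathbb C^5$. For small $\delta$, the first and second derivatives of $(W,X)$ differ from those of $(\hat w,\operatorname{Re}\hat z)$ by at most $C\epsilon_0$, where $C$ depends only on the model.*

For small $\epsilon_0$, the map $w\mapsto W$ is therefore a diffeomorphism of $\mathbb{CP}^1$, and it is holomorphic near $\infty$. Solving for $(w,y)$ in terms of $(W,X,\theta)$ immerses the part of $Z\times\Theta$ under consideration in $\mathbb{CP}^1\times\mathbb C^n$, with codimension zero.

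We replace the corresponding part of $O\times\Theta$ by the hypersurface
$$\rho=T_\varphi-\beta\,t(\theta)=0\tag{3.7}$$
of $Z\times\Theta$. It agrees with the old hypersurface near $\partial O$, and for $\theta\notin\operatorname{supp}t$. Only finitely many $Z$ have $t\not\equiv0$.

The hypersurface (3.7) is smooth. Where $\beta<1$, the function $T_\varphi$ is the product coordinate. Where $\beta=1$ and $0<t<1$, we have $dt\ne0$. At the other points we use that $0$ and $1$ are regular values of $T_\varphi$.

These three arguments remain valid when we deform $T_\varphi$ linearly to $T$, and then $T$ linearly to the product coordinate of $Z$. After that we can deform $t$ to $0$ through graphs. We obtain a smooth family of hypersurfaces which is constant outside a compact set. By Ehresmann's theorem it gives the required regular homotopy.

It remains to show that the new hypersurface is pseudoconcave.

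**Step 4. Points where (3.2) holds.** Here the defining function has the form $\rho=R(W,X,t)$, where $W,X$ are given by (3.4) up to translation, and $t$ is either $\tau$ or one of the functions (3.6). Consider the unit vectors $e\in\mathbb C^{16}$ which satisfy the seven conditions
$$\partial h(e)=\partial q_1(e)=\dots=\partial q_5(e)=\partial t(e)=0.$$
They are complex tangent to the hypersurface, and for them the first sum in (1.1) vanishes. With
$$a=(R_{\operatorname{Im}W},\,R_{\operatorname{Re}W},\,KR_X)\in\mathbb R^6$$
we obtain
$$-\delta\,\mathcal L\rho(e)=\sum_{j=0}^5a_jq_j(e)+a_0\big(\mathcal Lh(e)-q_0(e)\big)-\delta R_t\,\mathcal Lt(e).\tag{3.8}$$
No second derivative of $R$ occurs here, so the estimates below are uniform in $\varphi$. By Lemma 1.4, the first term takes both values $\pm|a|$. The last term is $O(\delta)$. We assume $K\ge1$, and distinguish three cases.

*Suppose $(u,y)\notin A$.* By (3.1) the second term is at most $|a|/2$ in absolute value, and $|a|\ge\eta$. Hence the Levi form takes both signs for small $\delta$.

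*Suppose $(u,y)\in A$ and $|R_X|\ge\eta'$.* Then $t\equiv1$ near the point, and $|a|\ge K\eta'$. The second term is bounded by a constant which depends only on the model and on the second derivatives of $h$ on $A$. We fix $K$ so that $K\eta'$ exceeds this constant. Again both signs occur.

*Suppose $(u,y)\in A$ and $|R_X|\le\eta'$.* Near the point our hypersurface is $S'\times\Theta$. By $(*)$, its rescaled section by $\{\zeta,z'\text{ constant}\}$ has a $2$-jet within $O(\epsilon_0)$ of that of the tube in (3.3). For $\epsilon_0$ small, depending only on the model, the section is pseudoconcave. Hence so is the hypersurface.

**Step 5. Points near a critical point of index $3$.** By (1.1), the complex Hessian of $T(\hat w,\operatorname{Re}\hat z)$ on $\mathbb C^5$ is the restriction of a Hermitian form of signature $(3,3)$ to a hyperplane in $\mathbb C^6$. It therefore has at least two eigenvalues of each sign.

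In the rescaled coordinates the second derivatives of $t$ are $O(\delta^2)$. So by $(*)$, the restriction of $\mathcal L\rho$ to $\mathbb C^5$ also has at least two eigenvalues of each sign. It takes both signs on the intersection of $\mathbb C^5$ with $\ker\partial\rho$.

**Step 6. The flat zones.** Here
$$\rho=f-\varphi(G),\qquad f=c+|X-X_0|^2-t(\theta),$$
and $f$ is a function of $y$ alone.

For the positive sign, choose a unit vector $e\in\mathbb C^4$ in the $z$ directions with $\partial f(e)=\partial G(e)=0$. It is complex tangent. By $(*)$,
$$\mathcal Lf(e)=\tfrac12\delta^{-2}+O(1),\qquad |\mathcal LG(e)|\le C\epsilon_0\delta^{-2}.$$
The second estimate holds also in the polar zones, because $|W|^{-2}$ has bounded derivatives for $|W|\ge R_0$. Thus $\mathcal L\rho(e)>0$ when $\epsilon_0$ and $\delta$ are small.

Each of the three functions $G$ in (2.3) is strictly subharmonic near its zero set, where at a pole we use the coordinate $1/W$. We may assume that this holds on $\{G\le2\epsilon\}$. By $(*)$, and since $W$ is holomorphic in $w$ near $\infty$, for small $\epsilon_0$ and $\delta$ we have
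$$G_{w\bar w}>0\ \text{ where }G\le2\epsilon,\qquad G_w\ne0\ \text{ where }\epsilon\le G\le2\epsilon.\tag{3.9}$$
Here and below, $1/w$ replaces $w$ near $w=\infty$. We now fix $\delta$. It remains to choose $\varphi$.

The part of the hypersurface in a flat zone lies in a compact set, independent of $\varphi$, on which $G\le2\epsilon$ and $0\le f\le2\epsilon$. On this set $df\ne0$. This is clear if $X\ne X_0$. If $X=X_0$, then $t=c-f$ lies in $(0,1)$, so $dt\ne0$. The constants below depend on this compact set, but not on $\varphi$.

Where $\varphi'$ is small, there is a complex tangent vector $e=\partial/\partial w+e'$, with $e'$ in the $y$ directions and $|e'|\le C\varphi'$. As $f$ does not depend on $w$, and $\varphi''\ge0$,
$$\mathcal L\rho(e)=\mathcal Lf(e')-\varphi'\mathcal LG(e)-\varphi''|\partial G(e)|^2\le-\varphi'G_{w\bar w}+C(\varphi')^2.$$
By (3.9), there is a $\kappa_0\in(0,\frac12)$ such that this is negative wherever $0<\varphi'\le\kappa_0$.

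Where $\epsilon\le G\le2\epsilon$, the forms $\partial f$ and $\partial G$ are linearly independent, since only the second involves $dw$. Choose $e$ with $\partial G(e)=1$, $\partial f(e)=\varphi'$ and $|e|\le C$. It is complex tangent, and
$$\mathcal L\rho(e)\le C_1-\varphi''.$$

There are finitely many flat zones to consider, so $\kappa_0$ and $C_1$ can be taken the same for all. Choose a profile with $\varphi'=\kappa_0/2$ on $[0,\epsilon]$, and with $\varphi''>C_1$ wherever $\kappa_0\le\varphi'\le\frac12$. Then the Levi form takes a negative value at every point of the flat zones. This completes the proof. ∎

## §4. Pseudoconcave CR structures on compact manifolds

**Theorem 4.1.** *Let $M$ be a compact real hypersurface immersed in a complex manifold $N$ of dimension $n+1$, with $n\ge21$. Then its CR structure is homotopic, through locally embeddable CR structures, to that of a real analytic pseudoconcave hypersurface in some complex manifold. If $N=(\mathbb{CP}^1)^{n+1}$, the homotopy can be taken to be induced by a regular homotopy in $N$.*

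*Proof.* Let $\nu$ be the normal bundle of $M$. We first find a $\nu$-valued Hermitian form $L$ on $HM$ with at least eight eigenvalues of each sign at every point.

Fix metrics on $HM$ and $\nu$. The Hermitian matrices with an eigenvalue of multiplicity at least $n-14$ have codimension $(n-14)^2-1$. For $n\ge21$ this exceeds $2n+1$. So the eigenvalues $\lambda_1\ge\dots\ge\lambda_n$ of a generic form satisfy $\lambda_8>\lambda_{n-7}$ everywhere. Subtract $\frac12(\lambda_8+\lambda_{n-7})$ times the metric, and approximate the result by a smooth form. The subtraction commutes with a change of sign, so it makes sense even if $\nu$ is not orientable. This gives $L$.

At any point of $M$ we can choose holomorphic coordinates $(w,y)$, centered there, in which $M$ is tangent to $\{v=0\}$ and $L$ restricts to $q_0$ on the $\zeta$ directions. We normalize Levi forms of graphs by the defining function $h-v$. A vector $e\in\mathbb C^{16}$ with $\partial h(e)=0$ is complex tangent to the graph, and its Levi form is $\mathcal Lh(e)$.

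By continuity, the point has a neighborhood with the following property. Any hypersurface sufficiently $\mathcal C^1$ close to $M$ is given there by a graph with $|dh|\le\epsilon_0$, and it satisfies (3.1) wherever its Levi form is sufficiently close to $L$. Cover $M$ by finitely many such neighborhoods. Triangulate $M$ so finely that each closed simplex lies in one of them, and let $Q$ be the skeleton of codimension one.

At a point where a section $f$ of $\nu$ has zero $1$-jet, the Levi form of its graph differs from that of $M$ by the Hermitian part of the Hessian of $f$ on $HM$, up to a nonzero constant factor. Hence there is a section $\sigma$ of the $2$-jet bundle, with zero $1$-jet part, whose associated Levi form is $L$. Theorem 1.2 gives a hypersurface $\mathcal C^1$ close to $M$, with Levi form close to $L$ near $\psi(Q)$. In particular it is pseudoconcave there.

The complement of $\psi(Q)$ is a finite disjoint union of open cells, each contained in one of our coordinate neighborhoods. Theorem 3.1 applies on each of them. The resulting regular homotopies are fixed near the boundaries of the cells, so the induced CR structures fit together to give a homotopy on $M$. The final structure is pseudoconcave.

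Extend the final immersions to collars, agreeing with the original collar near the boundaries of the cells. The pulled back complex structures define a complex structure on a neighborhood of the zero section of $\nu$. In this complex manifold, approximate $M$ in $\mathcal C^2$ by a real analytic hypersurface. Pseudoconcavity is preserved.

Suppose finally that $N=(\mathbb{CP}^1)^{n+1}$. At each point $M$ is transverse to one of the factors. Take affine coordinates $(w,y)$, with $w$ belonging to that factor. The normalization above is achieved by a linear map $(w,y)\mapsto(aw+\ell(y),By)$, which extends to an automorphism of $\mathbb{CP}^1\times\mathbb C^n$. So each local regular homotopy takes place in an open subset of $N$, and together they give a regular homotopy in $N$. ∎

We can now prove the existence theorem.

**Theorem 4.2.** *Let $M$ be a compact almost CR manifold of type $(n,1)$, with $n\ge21$. Then its structure is homotopic to a real analytic pseudoconcave CR structure. In particular, a compact manifold of dimension $2n+1\ge43$ has a pseudoconcave CR structure of type $(n,1)$ if and only if its tangent bundle is the sum of a complex vector bundle and a real line bundle.*

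*Proof.* Let $N$ be the total space of $\nu=TM/HM$. Its tangent bundle is isomorphic to the pullback of $HM\oplus(\nu\otimes\mathbb C)$. So $N$ has an almost complex structure $J_0$ which induces the given structure on the zero section. By Theorem 1.1 there is a homotopy $J_s$ with $J_1$ integrable. The bundles $TM\cap J_sTM$ give a homotopy of almost CR structures on $M$, ending with the structure of a real hypersurface. Now apply Theorem 4.1. ∎

**Remark.** The statement is false for small $n$. For $n=1$ the Levi form cannot be indefinite. For $n=2$ an indefinite Levi form splits $HM$ into two complex line bundles. On $S^5$ these would be trivial, and $S^5$ would be parallelizable. Hence $S^5$ has no pseudoconcave CR structure of type $(2,1)$.

## §5. Fields of meromorphic functions

Theorem 1.3 applies to all the structures constructed in §4. On a large class of manifolds we can also arrange that its bound is attained.

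**Theorem 5.1.** *Let $M$ be a compact connected stably parallelizable manifold of dimension $2n+1\ge43$. Then $M$ has a real analytic pseudoconcave immersion in $(\mathbb{CP}^1)^{n+1}$. If $f_0,\dots,f_n$ are its components, then $\mathcal K(M)$ is a finite extension of $\mathbb C(f_0,\dots,f_n)$, and has transcendence degree $n+1$.*

*Proof.* By Hirsch's theorem [H], $M$ immerses in $\mathbb R^{2n+2}=\mathbb C^{n+1}\subset(\mathbb{CP}^1)^{n+1}$. Apply the last statement of Theorem 4.1. The components of the new immersion are CR meromorphic functions with generically independent differentials. The conclusion follows from Theorem 1.3. ∎

This covers all tori and, by [KM], all homotopy spheres of odd dimension at least $43$. It also covers the boundary of a regular neighborhood of any finite connected $2$-complex in $\mathbb R^{2n+2}$. Hence every finitely presented group is the fundamental group of a compact pseudoconcave CR manifold of type $(n,1)$ with $n+1$ algebraically independent CR meromorphic functions. The poles of the $f_j$ cannot be avoided, since a compact pseudoconcave CR manifold has no CR immersion in a Stein manifold ([HN3], Proposition 3.2).

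Finally we return to complex manifolds.

**Theorem 5.2.** *Let $\overline\Omega$ be a compact connected almost complex manifold with nonempty boundary, of complex dimension at least $22$. Then its structure is homotopic to a complex structure, extending beyond the boundary, for which the Levi form of $\partial\Omega$ has a negative eigenvalue at every point.*

*Proof.* Attach an open collar and use Theorem 1.1. We may then assume that $\Omega$ is a relatively compact domain in a complex manifold. Follow the proof of Theorem 4.1 on each boundary component, choosing the charts so that $\Omega=\{v<h\}$. The first perturbation, and Step 2 in the proof of Theorem 3.1, are isotopies of the domain in this complex manifold.

In Step 3 remove only the rims of the lower side of $S$. This amounts to attaching to $\overline\Omega$ the regions
$$\{T_\varphi\le\beta t\}\subset Z\times\Theta,$$
with the complex structures pulled back from $\mathbb{CP}^1\times\mathbb C^n$. The deformation at the end of Step 3 gives a smooth family of compact complex manifolds with boundary. So the diffeomorphism type and the homotopy class of the structure do not change.

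Along the rims which we have kept, the defining function of the lower side has $R_{XX}$ negative definite. Hence (3.3) remains true if "pseudoconcave" is replaced by "has a negative Levi eigenvalue". With this change, Steps 4, 5 and 6 give a negative eigenvalue at every boundary point. ∎

The interior of such a manifold is pseudoconcave in the sense of [A]. In particular, if one point is removed from a compact connected almost complex manifold without boundary, of complex dimension $m\ge22$, the remaining manifold has a complex structure whose field of meromorphic functions has transcendence degree at most $m$.
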